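\documentclass[a4paper]{article}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{observation}[theorem]{Observation}
\newtheorem{example}[theorem]{Example}
\newcommand{\ta}{\mathtt{a}}
\newcommand{\tb}{\mathtt{b}}
\newcommand{\tc}{\mathtt{c}}
\newcommand{\ports}{\mathsf{ports}}
\newcommand{\reach}{\mathsf{reach}}
\newcommand{\lend}{{\vdash}}
\newcommand{\rend}{{\dashv}}

\title{Regular Expression Matching in $O(nm/\log^2 n)$ Time\\ by Partial Decompression}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the problem of matching a document of length $n$ against a regular expression of size $m$. The best running time known to us is $O(nm\log\log n/\log^{3/2}n+n+m)$, due to Bille and Thorup (2009). This leaves open whether one can save the factor $\log^2 n$ that has been available for edit distance since 1980.

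We show that one can. Membership, substring search and parsing can all be solved deterministically in time $O(nm/\log^2 n+n)$, over arbitrary integer alphabets. The same holds for all nondeterministic automata of bounded treewidth. For every fixed $\delta>0$, space $O(n+mn^{\delta})$ suffices, which is linear if $m\le n^{1-\delta}$.

The algorithm compresses the document, summarises parts of the automaton by precomputed reachability information, and expands only the few parts that carry a marker. This adapts the partial decompression that Schmid and Schweikardt used for evaluating spanners on straight-line programs. For documents that have a straight-line program of size $n^{1-\Omega(1)}$, and for $m$ polynomial in $n$, the method decides membership in randomised time $nm/2^{\Omega(\sqrt{\log n})}$.
\end{abstract}

\section{Introduction}

Regular expression matching asks whether a document $D$ of length $n$ belongs to the language $L(R)$ of a regular expression $R$ of size $m$. Algorithms for this task usually scan $D$ and find all of its prefixes that belong to $L(R)$. For example, if
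\[
R=(\ta\tb\vee\tc)^*\ta \qquad\text{and}\qquad D=\ta\tb\tc\ta\tb\ta,
\]
then these are the prefixes of lengths $1$, $4$ and $6$. Replacing $R$ by $\Sigma^*R$ turns this into a search for all positions at which a match ends.

Thompson's algorithm~\cite{Tho68} takes time $O(nm)$, and the question of improving it appears in Galil's list of open problems from 1985~\cite{Gal85}. A polynomial improvement would refute the strong exponential time hypothesis~\cite{BI16}. The remaining question is how many logarithmic factors can be saved. For $m=\Theta(n)$, saving more than seven would yield new algorithms for Formula-SAT~\cite{AB18}.

\subsection{Algorithms for Regular Expression Matching}

Myers~\cite{Mye92} saved one logarithmic factor. He cuts Thompson's automaton into modules of logarithmic size and tabulates each module. The space usage was later reduced by Bille and Farach-Colton~\cite{BF08}. Bille and Thorup~\cite{BT09} additionally read about $\sqrt{\log n}$ letters at a time, and obtain time
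\[
O\bigl(nm\log\log n/\log^{3/2}n+n+m\bigr)
\]
in linear space. We know of no better worst-case bound for logarithmic word size, even for binary alphabets and unrestricted space. There are faster algorithms for inputs on which few states are active~\cite{BG24}. For \emph{parsing}, where one must also report how the document matches, the fastest algorithms that we know save a single logarithmic factor~\cite{BG19}.

For edit distance over a fixed alphabet, Masek and Paterson~\cite{MP80} save $\log^2 n$. They handle a $\log n\times\log n$ tile of the dynamic programming table with one lookup. Over large alphabets, Grabowski~\cite{Gra16} gets within a factor $\log\log n$ of this for longest common subsequence. Regular expressions are harder to tile, because the Kleene star lets a run leave a module and return to it many times within one tile.

\subsection{Algorithmics on SLP-Compressed Documents}

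A \emph{straight-line program} (SLP) is a context-free grammar that generates a single word. An automaton with $q$ states can be run on an SLP of size $s$ in time $O(sq^3)$ by computing one transition matrix per non-terminal. For general nondeterministic automata, there is conditional evidence that one cannot substantially beat the better of this method and decompression~\cite{ABBK17}. Compression has also been used to speed up the edit distance computation~\cite{HLLW13}.

Schmid and Schweikardt~\cite{SS21} extended the matrix method to regular spanners, whose results are sets of markers placed in the document. Their central observation is that a few markers force only a small part of the SLP to be decompressed. Every unmarked part is still described by its precomputed matrix. Later work obtained constant delay~\cite{MR23}, direct access~\cite{Mun26} and ranked enumeration~\cite{Loh26} in this setting. That line of work is aimed at small automata and does not address the $O(nm)$ bound above.

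\subsection{Our Contribution}

Given $R$ and $D$, we consider three tasks:
\begin{itemize}
\item \emph{membership}: decide whether $D\in L(R)$;
\item \emph{search}: list all positions of $D$ at which a factor from $L(R)$ ends;
\item \emph{parsing}: if $D\in L(R)$, assign to every position of $D$ the letter occurrence of $R$ that reads it in one successful match.
\end{itemize}
For every fixed $\delta\in(0,1)$, we solve
\begin{enumerate}
\item[(1)] membership and search in time $O(nm/\log^2n+n)$ and space $O(n+mn^\delta)$ (Corollary~\ref{cor:main}),
\item[(2)] parsing within the same bounds (Theorem~\ref{thm:parse}),
\item[(3)] membership for a document given by an SLP of size $s$ in time $O(nm\log(nm)/2^{c\sqrt{\log(n/s)}})$, for some constant $c>0$ (Theorem~\ref{thm:slp}).
\end{enumerate}
The algorithms for (1) and (2) are deterministic, and the one for (3) is randomised. The bounds do not depend on the size of the alphabet. They hold for all automata of bounded treewidth.

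Result (1) improves the leading term of~\cite{BT09} by a factor $\sqrt{\log n}\,\log\log n$. It matches the linear space of~\cite{BT09} when $m\le n^{1-\delta}$, but uses more space for larger expressions. Result (3) is of interest when $m$ is so large that the matrix method is slower than decompression.

\subsection{Technical Approach}

Bille and Thorup deal with returning runs by recording, for each module, which factors of the current block of the document it accepts. For a block of length $\ell$ this is a matrix of about $\ell^2$ bits. It is recomputed for every block and has to fit into a word, which limits $\ell$ to about $\sqrt{\log n}$. We keep their combination of blocks with a bottom-up and a top-down pass over the modules. However, we compress the document so that only $n^{O(\delta)}$ different blocks occur. The matrices are then absorbed, once and for all, into tables for each pair of a module and a block. Over a fixed alphabet, this already allows $\ell=\Theta(\log n)$.

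Over a large alphabet, all blocks of logarithmic length may be different. Here we use the idea of~\cite{SS21}, applied to the automaton instead of the document. We \emph{mark} the transitions that can read the first or the last letter of a block. Only these carry information from one block to the next, so an unmarked region of the automaton can be replaced by a precomputed summary. We then cut the document at letters that are infrequent \emph{in the automaton}. Where such letters force us to cut often, there are correspondingly few markers, and the two effects cancel. Very rare letters are left out of the tables altogether, and the few modules that contain them are expanded on demand.

\subsection{Organisation}

Section~\ref{sec:basic} contains the notation. Sections~\ref{sec:automata} and~\ref{sec:cuts} describe how we divide the automaton and the document. Section~\ref{sec:prelim} provides the reachability routine on which all our algorithms rest. Section~\ref{sec:main} proves (1) and (2), Section~\ref{sec:slp} proves (3), and Section~\ref{sec:conclusion} lists open questions. The proofs for Sections~\ref{sec:automata} to~\ref{sec:prelim} are given in the appendix.

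\section{Basic Definitions}\label{sec:basic}

A document is a word $D=D[1]\cdots D[n]$ with $n\ge2$. We write $D[i..j]$ for $D[i]\cdots D[j]$ and $\varepsilon$ for the empty word. Logarithms are binary. We use a RAM with word size $\Theta(\log(n+m))$, and letters are integers bounded by a polynomial in $n+m$. Space is measured in words.

Regular expressions are built from letters and $\varepsilon$ by union, concatenation and star. The size of an expression is the number of nodes of its syntax tree. An \emph{NFA} is a tuple $M=(Q,\Delta,q_0,q_f)$ with a set $Q$ of states, an initial state $q_0$, a final state $q_f$, and a set $\Delta$ of transitions. A transition $(q,a,q')$ has \emph{origin} $q$, \emph{destination} $q'$, and a \emph{label} $a$ that is a letter or $\varepsilon$. We call it an $a$-transition. The treewidth of $M$ is that of its underlying undirected graph.

SLPs are in Chomsky normal form, and their size is their number of rules.

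\section{Decomposed Automata}\label{sec:automata}

\subsection{Tree Decompositions}

\begin{definition}
A \emph{$k$-decomposition} of an NFA $M$ is a rooted ordered tree $\mathcal T$ in which every node $v$ has at most two children and a \emph{bag} $B(v)$ of at most $k$ states, such that:
\begin{itemize}
\item for every state, the nodes whose bags contain it form a non-empty connected set;
\item every transition is \emph{stored} at exactly one node, whose bag contains its origin and its destination;
\item every node stores at most one transition;
\item the bag of the root contains $q_0$ and $q_f$.
\end{itemize}
The \emph{size} of $\mathcal T$ is its number of nodes.
\end{definition}

\begin{proposition}\label{prop:decomp}
From a regular expression of size $m$, one can compute in time $O(m)$ its Thompson automaton with a $6$-decomposition of size $O(m)$. For fixed $t$, and for an NFA of treewidth at most $t$ with $m$ states and transitions, one can compute a $(t+3)$-decomposition of size $O(m)$ in time $O(m)$.
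\end{proposition}

From now on, $k\ge3$ is a constant, $M$ is given with a $k$-decomposition $\mathcal T$, and $m$ denotes the size of $\mathcal T$.

\subsection{Pieces}

We will partition the nodes of $\mathcal T$ into connected sets, called \emph{pieces}. The \emph{top} of a piece is its node closest to the root. A piece $C$ is a \emph{child} of a piece $P$ if the parent of the top of $C$ lies in $P$. In this way, the pieces form a rooted tree. The following is a weighted form of the tree partitions in~\cite{Fre85,Mye92}.

\begin{lemma}\label{lem:pieces}
Let every node of $\mathcal T$ have a weight in $(0,1]$, and let $W$ be the total weight. In time $O(m)$ one can partition $\mathcal T$ into at most $2W+1$ pieces, each of weight less than $3$ and with at most five children.
\end{lemma}

\section{Compressing the Document}\label{sec:cuts}

We first add end letters $D[0]=\lend$ and $D[n+1]=\rend$ that occur nowhere else. We give $M$ a new initial state $q_{\lend}$ and the transition $\tau_{\lend}=(q_{\lend},\lend,q_0)$. This transition is stored at a new root with bag $\{q_{\lend},q_0,q_f\}$, which we include in $m$. No transition is labelled $\rend$.

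Fix an integer $\beta\ge2$; eventually $\beta=\Theta(\log n)$. For a letter $a$, let $f(a)$ be the number of $a$-transitions of $M$. Thus $\sum_af(a)\le m$. We call $a$ \emph{frequent} if $f(a)\ge m/2^\beta$, and \emph{rare} otherwise. The \emph{weight} of $a$ is
\[
w(a)=\begin{cases}\min\{i\ge1: f(a)\ge m/2^i\}&\text{if $a$ is frequent,}\\ \beta&\text{if $a$ is rare.}\end{cases}
\]
Hence $1\le w(a)\le\beta$. The weight of a word is the sum of the weights of its letters.

We scan $D[1..n]$ and close a \emph{chunk} whenever the letters read since the previous chunk have weight at least $\beta$. A \emph{remainder} of weight less than $\beta$ may be left at the end. This resembles variable-to-fixed-length coding, except that the frequencies are taken from $M$ and not from $D$.

\begin{definition}
In every chunk we select one position whose letter $a$ minimises $f(a)$ within the chunk. The selected positions, together with $0$ and $n+1$, are the \emph{cuts}. A \emph{step} is a pair $p<p'$ of consecutive cuts. Its \emph{type} is the word $D[p..p']$ with every rare letter replaced by a new symbol $\#$.
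\end{definition}

\begin{example}
Let $m=64$, $\beta=4$, $f(\ta)=32$, $f(\tb)=16$ and $f(\tc)=2$. Then $w(\ta)=1$ and $w(\tb)=2$, while $\tc$, $\lend$ and $\rend$ are rare. The document $\ta\ta\tb\,\ta\ta\ta\ta\,\tb\tc\,\ta\tb$ has three chunks and the remainder $\ta\tb$. We may take the cuts $0,3,4,9,12$. The types of the four steps are then $\#\ta\ta\tb$, $\tb\ta$, $\ta\ta\ta\ta\tb\#$ and $\#\ta\tb\#$.
\end{example}

The types play the role of the non-terminals of an SLP: there are few of them, and each is preprocessed once.

\begin{lemma}\label{lem:cuts}
The cuts and types have the following properties.
\begin{enumerate}
\item[(a)] Every type has length less than $4\beta$, and only its first and last symbol can be $\#$.
\item[(b)] At most $2^{4\beta+2}$ different types occur.
\item[(c)] $\sum_{p\text{ a cut}}f(D[p])\le nm/\beta+1$.
\item[(d)] In time $O(n+m\beta)$ one can compute the cuts, the list of the types that occur, and for each step a pointer to its type.
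\end{enumerate}
\end{lemma}

\section{Algorithmic Preliminaries}\label{sec:prelim}

In this section we fix a word $u$ and a partition of $\mathcal T$ into pieces. We describe how to run $M$ on $u$ piece by piece.

\subsection{Product Graphs and Their Summaries}

The \emph{product graph} $G_u$ has the vertices $Q\times\{0,\dots,|u|\}$. An $\varepsilon$-transition from $q$ to $q'$ gives the arcs $(q,i)\to(q',i)$ for all $i$. An $a$-transition, for a letter $a$, gives the arc $(q,i-1)\to(q',i)$ for every $i$ with $u[i]=a$. Each arc is \emph{owned} by the piece that stores its transition; we keep parallel arcs apart.

For a piece $P$ with top $v$, we define
\[
V(P)=\Bigl(\,\bigcup_{v'\in P}B(v')\Bigr)\times\{0,\dots,|u|\},\qquad
\ports(P)=\bigl(B(v)\cap B(\mathrm{parent}(v))\bigr)\times\{0,\dots,|u|\}.
\]
If $v$ is the root, we set $\ports(P)=\{q_f\}\times\{0,\dots,|u|\}$ instead. The \emph{interface} of $P$ consists of the ports of $P$ and the ports of its children. It is contained in $V(P)$, and so are the endpoints of all arcs owned by $P$. Let $G_P$ be the subgraph of $G_u$ that consists of $V(P')$ and the arcs owned by $P'$, for all pieces $P'$ in the subtree of $P$.

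\begin{observation}\label{obs:sep}
If a vertex of $G_P$ belongs to $V(P')$ for a piece $P'$ outside the subtree of $P$, then it is a port of $P$.
\end{observation}

Indeed, the state of this vertex occurs in a bag in the subtree of the top of $P$, and also in a bag outside that subtree. By connectedness, it occurs in the bags of the top and of its parent.

\begin{definition}
The graph $H_P$ has the vertex set $V(P)$. It contains the arcs owned by $P$. In addition, for every child $C$ of $P$ and all ports $x,y$ of $C$ such that $y$ is reachable from $x$ in $G_C$, it contains a \emph{shortcut} $x\to y$. For $X\subseteq V(P)$, let $\reach_P(X)$ be the set of vertices reachable from $X$ in $H_P$, including $X$ itself.
\end{definition}

\subsection{Technical Lemmas}

\begin{lemma}\label{lem:shortcut}
Let $x,y\in V(P)$. Then $y$ is reachable from $x$ in $H_P$ if and only if it is reachable from $x$ in $G_P$.
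\end{lemma}

In particular, the graphs $H_P$ can be built bottom-up. The shortcuts for a child $C$ are found by one search in $H_C$ from each port of $C$.

Now let a set $Z_P\subseteq V(P)$ of \emph{sources} be given for every piece $P$. We first evaluate an \emph{upward call} at every piece, children before parents. We then evaluate a \emph{downward call} at every piece, parents before children. With $C$ ranging over the children of $P$, the calls are
\begin{align}
U_P&=\reach_P\Bigl(Z_P\cup\bigcup_{C}\bigl(U_C\cap\ports(C)\bigr)\Bigr),\label{eq:up}\\
W_P&=\reach_P\Bigl(Z_P\cup\bigcup_{C}\bigl(U_C\cap\ports(C)\bigr)\cup\bigl(W_{\mathrm{parent}(P)}\cap\ports(P)\bigr)\Bigr).\label{eq:down}
\end{align}
At the root, the last term of~\eqref{eq:down} is omitted. Only interface vertices are passed between calls. Two-pass schemes of this kind are standard for path problems on tree decompositions~\cite{CZ00}.

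\begin{lemma}\label{lem:passes}
For every piece $P$, the set $W_P$ consists of exactly those vertices of $V(P)$ that are reachable in $G_u$ from some source.
\end{lemma}

\section{Matching on Arbitrary Documents}\label{sec:main}

\subsection{Membership and Search}

\begin{theorem}\label{thm:main}
Let $\gamma=24k+10$, and let $\beta$ be an integer with $2\le\beta\le(\log n)/\gamma$. The set of all $i$ with $D[1..i]\in L(M)$ can be computed in time $O(n+nm/\beta^2+m2^{\gamma\beta})$ and space $O(n+m2^{\gamma\beta})$.
\end{theorem}

\begin{proof}
We use the end letters, cuts and types of Section~\ref{sec:cuts}.

\medskip\noindent\textbf{Active transitions.}
For a cut $p$, let $S_p$ be the set of $D[p]$-transitions $\tau$ such that some path from $q_{\lend}$ reads $D[0..p]$ and ends with $\tau$. Thus $S_0=\{\tau_{\lend}\}$. For every letter $a$, we number the $a$-transitions according to the preorder of their nodes in $\mathcal T$. We store $S_p$ as a packed array of $f(D[p])$ bits in this order.

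Consider a step $p<p'$ and write $D[p..p']=aua'$. If $\tau\in S_p$ has destination $q$, we make $(q,0)$ a source in the piece that stores $\tau$. A path that reads $D[0..p+i]$ can be split after the transition that reads $D[p]$. Therefore a vertex $(q,i)$ of $G_u$ is reachable from a source if and only if some path from $q_{\lend}$ to $q$ reads $D[0..p+i]$. This has two consequences.
\begin{itemize}
\item An $a'$-transition with origin $q$ belongs to $S_{p'}$ if and only if $(q,|u|)$ is reachable. We call this vertex the \emph{target} of the transition.
\item For $0\le i\le|u|$, the prefix $D[1..p+i]$ is accepted by the original automaton if and only if $(q_f,i)$ is reachable. This vertex is a port of the root piece.
\end{itemize}
By Lemma~\ref{lem:passes}, it suffices to evaluate the calls~\eqref{eq:up} and~\eqref{eq:down} on the interfaces and targets, for one step after the other. This covers all prefix lengths $0,\dots,n$.

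\medskip\noindent\textbf{Preprocessing.}
We do the following for every type. By Lemma~\ref{lem:cuts}(a), the type determines $u$. It also determines $a$ if $a$ is frequent, and $a'$ if $a'$ is frequent.

Call a node of $\mathcal T$ \emph{marked} if it stores a transition labelled by a frequent letter from $\{a,a'\}$. Give every node the weight $1/\beta^2$, and add $1/\beta$ if it is marked. Since $\beta\ge2$, all weights are at most $1$. Lemma~\ref{lem:pieces} yields pieces with fewer than $3\beta^2$ nodes and fewer than $3\beta$ marked nodes. For every step of this type, the number of pieces is at most
\begin{equation}\label{eq:count}
1+2m/\beta^2+2\bigl(f(a)+f(a')\bigr)/\beta .
\end{equation}

We record the piece of every transition and build all graphs $H_P$, with locally numbered vertices. A piece has at most $4k\beta$ ports. So $H_P$ has $O(\beta^3)$ vertices and arcs, of which $O(\beta^2)$ are shortcuts, and a search in $H_P$ takes time $O(\beta^3)$.

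Next we compute a table for every piece $P$. An index of the table consists of
\begin{itemize}
\item one bit for each $a$-transition stored in $P$, if $a$ is frequent, and
\item one bit vector over $\ports(P)$ and one over $\ports(C)$ for every child $C$.
\end{itemize}
It describes a set $X\subseteq V(P)$ of sources and interface vertices. The table entry contains the intersection of $\reach_P(X)$ with each of these at most six sets of ports. If $a'$ is frequent, it also contains one bit for each $a'$-transition stored in $P$, which tells whether the target of the transition is in $\reach_P(X)$.

Indices and entries have at most $3\beta+6\cdot4k\beta\le\log n$ bits. Each entry is computed by one search. There are at most $m$ pieces per type and at most $2^{4\beta+2}$ types. Hence the preprocessing takes time and space
\[
O\bigl(2^{4\beta}\cdot m\cdot2^{(24k+3)\beta}\cdot\beta^3\bigr)=O(m2^{\gamma\beta}).
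\]

In preorder, the nodes of $P$ form one interval from which at most five subintervals are removed. So for each letter, the transitions with that label stored in $P$ occupy at most six intervals of the corresponding bit array. We record these intervals for the frequent letters in $\{a,a'\}$.

\medskip\noindent\textbf{Executing a step.}
Call a piece \emph{open} if it stores a transition labelled by a rare letter from $\{a,a'\}$, and \emph{closed} otherwise. There are fewer than $2m/2^\beta$ such transitions. We go through them and flag their pieces.

In a closed piece, all sources and targets belong to marked nodes. A call therefore amounts to one table lookup. Its index is assembled from at most six port vectors and at most six intervals of $S_p$, each of $O(\log n)$ bits. After the downward call, we copy the target bits into at most six intervals of $S_{p'}$. All this takes constant time.

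In an open piece $P$, we scan the transitions stored in $P$ and read the bits of its $a$-transitions from $S_p$. We evaluate the call by a search in $H_P$. After the downward call, we write the bits of the $a'$-transitions of $P$ into $S_{p'}$. All this takes time $O(\beta^3)$.

Every $a'$-transition is stored in exactly one piece, so all bits of $S_{p'}$ are written. Finally, we read off the accepted prefixes from the ports of the root, in time $O(|u|+1)$.

\medskip\noindent\textbf{Complexity.}
In one step, the open pieces cost $O(m\beta^3/2^\beta)=O(m/\beta^2)$ in total. Together with~\eqref{eq:count}, the step takes time
\begin{equation}\label{eq:step}
O\bigl(1+|u|+m/\beta^2+(f(a)+f(a'))/\beta\bigr).
\end{equation}
There are at most $n+1$ steps, their inner words $u$ have total length at most $n$, and every cut belongs to at most two steps. By Lemma~\ref{lem:cuts}(c), the sum of~\eqref{eq:step} over all steps is $O(n+nm/\beta^2)$. Apart from the tables, we use space $O(n+m)$.
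\end{proof}

\begin{corollary}\label{cor:main}
Fix $\delta\in(0,1)$. Membership and search for regular expressions of size $m$ can be solved in time $O(nm/\log^2n+n)$ and space $O(n+mn^\delta)$. The same holds for NFAs of bounded treewidth with $m$ states and transitions.
\end{corollary}

\begin{proof}
Apply Proposition~\ref{prop:decomp} and Theorem~\ref{thm:main} with $\beta=\lfloor\delta(\log n)/\gamma\rfloor$. Then $m2^{\gamma\beta}\le mn^\delta=O(nm/\log^2n)$. If $\beta<2$, then $n$ is bounded by a constant and we simulate the automaton directly.

For search, replace all letters of $D$ that do not occur in the automaton by one new letter. Add a new initial state with an $\varepsilon$-transition to $q_0$ and with a loop for each of the at most $m+1$ remaining letters. The size stays $O(m)$ and the treewidth stays bounded. The accepted prefixes now end exactly where a match ends.
\end{proof}

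Smaller values of $\beta$ give a trade-off. For $3/4<\alpha<1$, the choice $\beta=\lfloor\log^\alpha n\rfloor$ yields time $O(nm/\log^{2\alpha}n+n)$, which still improves on~\cite{BT09}, with space $O(n)+mn^{o(1)}$.

\subsection{Parsing}

The \emph{trace} of a path in $M$ or in $G_u$ is the sequence of transitions that it uses, with the $\varepsilon$-transitions left out. In Thompson's automaton, the letter transitions correspond to the letter occurrences of the expression. So parsing means finding the trace of an accepting path.

\begin{theorem}\label{thm:parse}
Fix $\delta\in(0,1)$. If $D\in L(M)$, then the trace of an accepting path for $D$ can be computed in time $O(nm/\log^2n+n)$ and space $O(n+mn^\delta)$.
\end{theorem}

\begin{proof}
We extend the preprocessing of Theorem~\ref{thm:main}. With every shortcut, we store the trace of one path that it stands for. These traces are computed bottom-up and have length less than $4\beta$. For every table entry and every vertex $y$ that the entry reports as reached, we store a \emph{witness}. It consists of a bit of the index that is set, and the trace of a path in $G_P$ from the vertex $x$ of that bit to $y$. This multiplies the cost of the preprocessing by a polynomial in $\beta$, which we absorb by decreasing $\beta$ by a constant factor. In an open piece, a witness for a given $y$ is found by one search in time $O(\beta^3)$.

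We treat the steps from last to first. For a step $p<p'$, we are given $S_p$ and a reachable vertex $y$ of $G_u$. In the last step, $y=(q_f,|u|)$ is a port of the root piece. Otherwise, $y$ is the target of the transition that has already been chosen for position $p'$, and we start at the piece that stores this transition. We execute the step again and keep the arguments of all calls. Then we take the witness for $y$ in the downward call of the starting piece, and proceed according to its vertex $x$:
\begin{itemize}
\item if $x$ was passed down by the parent, we continue with the witness for $x$ in the downward call of the parent;
\item if $x$ was passed up by a child, we continue with the witness for $x$ in the upward call of that child;
\item if $x$ is the source of some $\tau\in S_p$, we choose $\tau$ for position $p$ and stop.
\end{itemize}
An upward call receives nothing from the parent. So we first ascend and then descend in the tree of pieces, and we visit each piece at most twice. The traces of the witnesses, concatenated in reverse order of their discovery, form the trace of a path from the source of $\tau$ to $y$. This trace has length $|u|$. The time spent on the step is therefore bounded by~\eqref{eq:step}.

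It remains to supply the sets $S_p$ in reverse order, which we do by checkpointing. Divide the steps into at most $\lceil n^\delta\rceil$ consecutive groups of almost equal size. In one forward run, store $S_p$ at the beginning of each group. Then treat the groups recursively, from last to first. The recursion has depth $O(1/\delta)$, and each level executes every step once. At any time, $O(n^\delta/\delta)$ arrays of at most $m$ bits are stored.
\end{proof}

\section{Matching on SLP-Compressed Documents}\label{sec:slp}

If $D$ is highly compressible, then even long blocks repeat. Long blocks cannot be tabulated, but every call of $\reach_P$ is a Boolean matrix-vector product, and the same matrix is used many times. We can therefore apply the following result.

\begin{theorem}[Larsen and Williams~\cite{LW17}]\label{thm:lw}
For some $c_0>0$, there is a randomised algorithm that receives a Boolean $N\times N$ matrix and then up to $N$ vectors, one at a time, and returns each Boolean matrix-vector product before it receives the next vector. Its total running time is $O(N^3/2^{c_0\sqrt{\log N}})$. For every fixed input, all its answers are correct with probability at least $2/3$.
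\end{theorem}

\begin{theorem}\label{thm:slp}
There is a constant $c>0$ such that, given an SLP of size $s\le n$ for $D$, one can decide whether $D\in L(M)$ in time $O\bigl(nm\log(nm)/2^{c\sqrt{\log(n/s)}}\bigr)$, with error probability at most $1/3$.
\end{theorem}

\begin{proof}
Let $\ell=\lfloor(n/s)^{1/4}\rfloor$, so that $s\ell^4\le n$. If $m\le\ell$, then the matrix method (see~\cite[Section 4.3]{SS21}) takes time $O(sm^3)=O(nm/\ell^2)$. So assume $m>\ell$. We decompress $D$ in time $O(n)=O(nm/\ell)$ and cut it into blocks of length $\ell$; the last block may be shorter. No end letters are needed here.

At most $s\ell+1$ of the blocks are different. To see this, take the lowest node of the derivation tree that covers a given block of length $\ell$. If $\ell=1$, its rule determines the block. Otherwise, the block is determined by this rule and by the number of its letters that lie below the left child. We identify equal blocks by radix sort.

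Apply Lemma~\ref{lem:pieces} with all weights equal to $1/\ell$. This gives at most $3m/\ell$ pieces with fewer than $3\ell$ nodes each. For every different block $u$ and every piece $P$, we build $H_P$, which has size $O(\ell^2)$. We also compute the reachability matrix of $H_P$ on the $O(\ell)$ vertices that lie in the interface or have second component $0$ or $|u|$. There are $O(sm)$ such matrices, and computing them takes total time $O(sm\ell^3)=O(nm/\ell)$.

We now scan the blocks and maintain a set of states, initially $\{q_0\}$. For a block $u$, the sources of a piece $P$ are the vertices $(q,0)\in V(P)$ with $q$ in the current set. The new set consists of the states $q$ for which $(q,|u|)$ is reachable. We accept if the last set contains $q_f$. By Lemma~\ref{lem:passes}, each block requires two matrix-vector products per piece and $O(m)$ further time.

Altogether there are $O(nm/\ell^2)$ products. For each matrix, we divide its products into consecutive batches of at most $\ell$. This gives $O(nm/\ell^3+sm)$ batches. We serve each batch by Theorem~\ref{thm:lw}, after padding the matrix to a dimension $N=O(\ell)$ with $N\ge\ell$. The total time is
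\[
O\bigl(nm/2^{c_0\sqrt{\log\ell}}+sm\ell^3\bigr)=O\bigl(nm/2^{c_0\sqrt{\log\ell}}+nm/\ell\bigr).
\]

To control the error, we run $O(\log(nm))$ independent copies for each batch and take coordinatewise majorities. Until the first error, the vectors are those of the error-free execution, and these are fixed by the input. A Chernoff bound and a union bound over all products give error probability at most $1/3$. The claim follows since $\ell\ge(n/s)^{1/4}/2$.
\end{proof}

\section{Conclusion}\label{sec:conclusion}

Regular expression matching and parsing admit the same $\log^2n$ speed-up as edit distance, and they do so over every integer alphabet. On polynomially compressible documents, and for expressions of polynomial size, the speed-up for membership exceeds every power of $\log n$.

Two questions remain. The first is whether time $O(nm/\log^2n+n)$ is possible in linear space when $m$ is close to $n$ or larger. Our tables depend on everything below a piece, so different pieces cannot share them. The second is whether the exponent $2$ can be raised towards the barrier of~\cite{AB18}. Over a binary alphabet, our algorithm already spends only constant time per tile with a boundary of $\Theta(\log n)$ bits, so we expect that this requires a different approach.

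\appendix
\section*{APPENDIX}

\section{Proofs omitted in Section~\ref{sec:automata}}

\subsection*{Proof of Proposition~\ref{prop:decomp}}

In Thompson's automaton, every node $e$ of the syntax tree has two states $i_e$ and $o_e$. A leaf labelled $a$ contributes the transition $(i_e,a,o_e)$. An inner node contributes the following $\varepsilon$-transitions:
\begin{itemize}
\item for $e=g\vee h$: $i_e\to i_g$, $i_e\to i_h$, $o_g\to o_e$ and $o_h\to o_e$;
\item for $e=gh$: $i_e\to i_g$, $o_g\to i_h$ and $o_h\to o_e$;
\item for $e=g^*$: $i_e\to i_g$, $o_g\to i_g$, $o_g\to o_e$ and $i_e\to o_e$.
\end{itemize}
The two states of the root are initial and final, respectively. Let $B(e)$ consist of the at most six states of $e$ and its children, and store at $e$ the transitions that $e$ contributes. Every state occurs in one bag or in two adjacent bags. Replacing every node by a path of at most four copies ensures that each node stores at most one transition.

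For an NFA of treewidth at most $t$, compute a rooted tree decomposition with $O(m)$ bags of size at most $t+1$ in linear time~\cite{Bod96}. Add $q_0$ and $q_f$ to all bags. For a transition, consider the highest node that contains its origin and the highest node that contains its destination. Some bag contains both states, so the deeper of these two nodes contains both, and we store the transition there. Finally, replace every node by a path of copies, with one copy for each child and each stored transition, and at least one copy. \qed

\subsection*{Proof of Lemma~\ref{lem:pieces}}

We compute a \emph{load} for every node, bottom-up. The load of $v$ is the weight of $v$ plus a contribution from each child. A child of load less than $1$ contributes its load. A child of load at least $1$ contributes $1/2$. The tops of the pieces are the root and all nodes of load at least $1$. Every other node joins the piece of its parent.

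Every load is less than $3$. The load of the top of a piece equals the weight of the piece plus half the number of its children. So each piece has weight less than $3$ and at most five children. If there are $r$ pieces, then the loads of their tops sum to $W+(r-1)/2$. All tops except possibly the root have load at least $1$. Hence $r-1\le W+(r-1)/2$, that is, $r\le2W+1$. \qed

\section{Proof omitted in Section~\ref{sec:cuts}}

\subsection*{Proof of Lemma~\ref{lem:cuts}}

(a) Every letter has weight at most $\beta$, so every chunk has weight less than $2\beta$. Let $p<p'$ be a step. Then $D[p..p']$ is contained in one of the following:
\begin{itemize}
\item two adjacent chunks;
\item $\lend$ followed by the first chunk;
\item the last chunk followed by the remainder and $\rend$;
\item the remainder with both end letters, if there is no chunk.
\end{itemize}
In each case its weight is less than $4\beta$, and so is its length.

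A rare letter in $D[1..n]$ has weight $\beta$ and therefore closes a chunk. So the remainder contains no rare letter, and every chunk contains at most one. A rare letter has a smaller value of $f$ than every frequent letter, so its position is selected. Thus all rare letters are at cuts.

(b) A frequent letter satisfies $2^{-w(a)}\le f(a)/m$. Hence the sum of $2^{-w(a)}$ over all frequent letters is at most $1$. Let $N_j$ be the number of words of weight exactly $j$ over the frequent letters. Then $N_0=1$, $N_j=0$ for $j<0$, and for $j\ge1$ we obtain by induction
\[
N_j=\sum_{a\text{ frequent}}N_{j-w(a)}\le\sum_{a\text{ frequent}}2^{j-w(a)}\le2^j .
\]
So fewer than $2^{4\beta}$ such words have weight less than $4\beta$. By the proof of (a), every type is one of these words, possibly with $\#$ attached on the left, on the right, or on both sides.

(c) Every letter satisfies $f(a)\le2m/2^{w(a)}$. This is immediate if $a$ is rare or $w(a)=1$, and otherwise it follows from the minimality of $w(a)$. Since $2j\le2^j$ for all integers $j\ge1$, we get $w(a)f(a)\le m$. Now let $a_1\cdots a_r$ be a chunk, and let $a$ be the letter at its cut. Then
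\[
\beta f(a)\le\sum_{i=1}^rw(a_i)f(a)\le\sum_{i=1}^rw(a_i)f(a_i)\le rm .
\]
Summing over all chunks bounds the contribution of the selected positions by $nm/\beta$. The two remaining cuts contribute $f(\lend)+f(\rend)=1$.

(d) By radix sort, we rename the letters of $D$ and $M$ to integers of size $O(n+m)$ and count the values $f(a)$, in time $O(n+m)$. Letters that do not occur in $M$ are rare. The weights of the others are found in time $O(m\beta)$. One scan of $D$ then yields the cuts. The types of all steps have total length $O(n)$, so they can be sorted lexicographically, and hence grouped, in time $O(n+m)$~\cite[Section 3.2]{AHU74}. \qed

\section{Proofs omitted in Section~\ref{sec:prelim}}

\subsection*{Proof of Lemma~\ref{lem:shortcut}}

Every arc of $H_P$ stands for a path in $G_P$, which proves one direction. Conversely, take a path from $x$ to $y$ in $G_P$. Split it into single arcs owned by $P$ and maximal non-empty runs of arcs from $G_C$, for one child $C$ at a time. An endpoint of such a run is either one of $x,y\in V(P)$, or it is incident to an arc that is not in $G_C$. In both cases it belongs to $V(P')$ for a piece $P'$ outside the subtree of $C$. By Observation~\ref{obs:sep}, it is a port of $C$. So every run can be replaced by a shortcut. \qed

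\subsection*{Proof of Lemma~\ref{lem:passes}}

Let $Z^{\downarrow}_P$ be the union of the sets $Z_{P'}$ over all pieces $P'$ in the subtree of $P$.

\smallskip\noindent\emph{Claim.} The set $U_P$ consists of the vertices of $V(P)$ that are reachable from $Z^{\downarrow}_P$ in $G_P$.

\smallskip\noindent\emph{Proof of the claim.} We use bottom-up induction. By Lemma~\ref{lem:shortcut} and the induction hypothesis, all vertices of $U_P$ are reachable in this way. Conversely, take a path in $G_P$ from $z\in Z^{\downarrow}_P$ to $y\in V(P)$. If $z\in Z_P$, then $y\in U_P$ by Lemma~\ref{lem:shortcut}.

Otherwise $z\in Z^{\downarrow}_C$ for a child $C$. Let $x$ be the last vertex of the longest, possibly empty, prefix of the path that uses only arcs of $G_C$. Then $x$ is a vertex of $G_C$. Moreover, either $x=y$, or $x$ is incident to an arc that is not in $G_C$. By Observation~\ref{obs:sep}, $x$ is a port of $C$, and by induction $x\in U_C$. The rest of the path leads from $x\in V(P)$ to $y$ in $G_P$. Hence $y\in U_P$ by Lemma~\ref{lem:shortcut}. This proves the claim.

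\smallskip
We prove the lemma by top-down induction. At the root, $G_P=G_u$ and $W_P=U_P$, so the claim applies. Let $P$ be any other piece. By the claim, Lemma~\ref{lem:shortcut} and the induction hypothesis, all vertices of $W_P$ are reachable from a source.

Conversely, take a path in $G_u$ from a source $z$ to $y\in V(P)$. Let $x$ be the first vertex of its longest, possibly empty, suffix that uses only arcs of $G_P$. Then $x$ is a vertex of $G_P$. If this suffix is the whole path and $z\in Z^{\downarrow}_P$, then $y\in U_P\subseteq W_P$.

Otherwise, $x$ is incident to an arc that is not in $G_P$, or $x$ is a source of a piece outside the subtree of $P$. By Observation~\ref{obs:sep}, $x$ is a port of $P$, and therefore $x\in V(\mathrm{parent}(P))$. Since $x$ is reachable from a source, the induction hypothesis gives $x\in W_{\mathrm{parent}(P)}$. So $x$ belongs to the argument of the downward call at $P$, and $y\in W_P$ by Lemma~\ref{lem:shortcut}. \qed

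\end{document}
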